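\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The palette threshold in random greedy edge colouring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Colour the edges of a graph in a prescribed order, giving each a uniformly random legal colour. We determine how many colours this algorithm needs in the worst case: for maximum degree $\Delta$ the threshold is $\gamma_*\Delta$, where $\gamma_*=(1-e^{-4\pi/\sqrt{27}})^{-1}=1.0977\ldots$. Above the threshold it succeeds with high probability on every ordered $n$-vertex graph, provided that $\Delta\gg\log^2n$. Below the threshold it fails on a bipartite graph of size polynomial in $\Delta$. The constant is the point at which the linearised survival equations lose stability in $L^2$.
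\end{abstract}

\section{Introduction}

In random greedy edge colouring we are given $k$ colours and a simple graph with an ordering of its edges. Each edge in turn receives a uniformly random colour among those not yet used at either of its ends, and the algorithm \emph{fails} if there is none. The graph and the order are arbitrary but fixed in advance (an \emph{oblivious adversary}). Suppose that there are $n$ vertices and all degrees are at most $\Delta$. We prove that the worst-case threshold is $k\sim\gamma_*\Delta$, where
\[
 \gamma_*=\frac1{1-e^{-R_*}}=1.0977\ldots,\qquad R_*=\frac{4\pi}{3\sqrt3}.
\]
For fixed $\gamma>\gamma_*$ and $\Delta\gg\log^2n$, the algorithm succeeds with high probability whenever $k\ge\gamma\Delta$ (Theorem~\ref{thm:success}). For fixed $\gamma<\gamma_*$ and $k\le\gamma\Delta$, it fails with high probability on some ordered graph with $\Delta^{O(1)}$ vertices (Theorem~\ref{thm:failure}).

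Bar-Noy, Motwani and Naor~\cite{BMN} proposed this algorithm in 1992 and conjectured that $(1+o(1))\Delta$ colours suffice for it when $\Delta\gg\log n$. Progress on online edge colouring has mostly come from other algorithms: Kulkarni, Liu, Sah, Sawhney and Tarnawski~\cite{KLSST} achieved $(e/(e-1)+o(1))\Delta$ colours, and then Blikstad, Svensson, Vintan and Wajc~\cite{BSVW24,BSVW25} achieved $(1+o(1))\Delta$. Random greedy colouring itself was understood on trees, and Dudeja, Goswami and Saks~\cite{DGS} showed that $(1+\varepsilon)\Delta$ colours suffice if the order is random or if $n=O(\Delta)$. It cannot improve on the trivial bound when $\Delta=O(\log n)$, and simulations suggest that it needs $e\Delta/(e-1)\approx1.58\Delta$ colours against an \emph{adaptive} adversary~\cite{BSVW25}. We know of no published analysis giving any constant below $2$ for general graphs and orders. Our results show that the conjectured number of colours is too small, but by less than ten per cent. We do not prove success in the range $\log n\ll\Delta=O(\log^2n)$.

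\subsubsection*{Statement on AI use and attribution}

This paper was written by an AI system. Its guiding idea is taken from Keevash's work on random greedy matching~\cite{Keevash}: a greedy process follows its tree prediction if the linearised survival equations are stable in an averaged norm, and a negative eigenmode can destroy that prediction. The corresponding recurrence for edge colouring, and its stability in the supremum norm, appear in~\cite{KLSST}. Bounding variances by flows goes back to~\cite{DS,Sinclair}, and deducing concentration from a Poincar\'e inequality to~\cite{GM}. Section~\ref{sec:amplify} makes rigorous a version of the bias amplification described heuristically in~\cite[Appendix~A.3]{BSVW25}, and ends with a counting step from~\cite{BMN}.

\subsubsection*{Contents of the paper}

Section~\ref{sec:motivation} explains where the constant comes from. Part~I proves success above the threshold and Part~II proves failure below it. The two parts are independent. Throughout, $K$ denotes a large constant depending only on $\gamma$, which may change from line to line, and $\Delta$ is sufficiently large.

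\section{Motivation and proof strategy}\label{sec:motivation}

The \emph{palette} $A_u$ of a vertex is the set of colours not yet used at $u$. Until the algorithm fails, its size $m_u$ is deterministic. The \emph{list} of an arriving edge $uv$ is $A_u\cap A_v$. Apart from these definitions, this section is heuristic and is not used in the proofs.

\subsection{The tree prediction}

In a forest the palettes at the ends of an arriving edge are independent and uniform, so the list has size about $m_um_v/k$. Cycles allow many palettes to share a preference for certain colours. Suppose that a colour survives at $u$ with probability $(m_u/k)(1+x_u)$. If we treat the two ends of $uv$ as independent and linearise, the edge has the effect
\[
 x_u\longleftarrow x_u-\frac{x_v}{m_u-1}.
\]
Give $u$ the clock $r=\log(k/m_u)$, which runs up to $R=\log(k/(k-\Delta))$. Then $x_u'(r)=-f(r)$, where $f(r)$ is the bias of the neighbour met at time $r$.

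\subsection{Two kinds of stability}

In the supremum norm the map $f\mapsto x_u$ has norm $R$. It is therefore stable when $k>e\Delta/(e-1)$, which is the barrier in~\cite{KLSST}. However, an oblivious adversary cannot select a bias. It can only amplify random fluctuations, and those of $N$ vertices have size $N^{-1/2}$. As in the Kesten--Stigum bound~\cite{KS}, what matters is the sum of the squared biases.

Edges arrive at $u$ with density proportional to $e^{-r}$, so we should consider integration as an operator on $L^2([0,R],e^{-r}dr)$. Its norm reaches $1$ at
\begin{equation}\label{eq:Rstar}
 R=\int_0^\infty\frac{dw}{1-w+w^2}=R_*,
\end{equation}
with extremal function $x(r)=e^{r/2}\sin(\sqrt3r/2)$.

\subsection{From stability to the actual process}

In~\cite{Keevash} the priorities are random, and a backwards query can be coupled to an independent tree. An adversarial order allows dependency chains of any length, so we follow the chains of influence exactly, keeping their signs. The effect of the random choices is encoded by a flow on proper colourings, which obeys the linearised equations up to small errors. Stability bounds the energy of this flow and gives a Poincar\'e inequality. By symmetry, concentration alone then shows that all colours are treated alike.

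\subsection{From instability to failure}

The derivative of the extremal function is a multiple of $e^r x(R_*-r)$. This suggests joining vertices at time $r$ to vertices at time $R-r$. We do so along a sequence of shrinking vertex classes. When $R>R_*$, the bias grows faster than the noise of the classes and becomes visible while they are still large. A short nonlinear phase then turns it into failure.

\part{Success above the threshold}

Section~\ref{sec:success} deduces the theorem from a Poincar\'e inequality, which is proved in Section~\ref{sec:poincare}.

\section{The success theorem and bootstrap}\label{sec:success}

\begin{theorem}[Success]\label{thm:success}
Fix $\gamma>\gamma_*$ and let $k\ge\gamma\Delta$. On any ordered simple graph with $n$ vertices and maximum degree at most $\Delta$, random greedy edge colouring fails with probability at most $n^5e^{-\sqrt\Delta/K}$.
\end{theorem}

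We may assume $k<2\min\{\Delta,n\}$, as otherwise failure is impossible. Put $\alpha=1-1/\gamma>e^{-R_*}$, so that every palette has size at least $\alpha k$. Let $\delta>0$ be a sufficiently small constant depending on $\gamma$.

\subsection{Hazards and moves}

Let the edges be $e_1,\dots,e_M$. Write $A_u^t$ for the palette just before $e_t$ is coloured, $L_t$ for the list of $e_t$, and $Z_t=|L_t|$. Let $\Omega_t$ be the set of proper colourings of $e_1,\dots,e_t$. The algorithm produces $\sigma\in\Omega_t$ with probability $P_t(\sigma)=\prod_{s\le t}Z_s^{-1}$. A \emph{move} at $\sigma$ is a pair $(f,c)$ such that $f$ is a coloured edge and $c$ is unused at both its ends. Recolouring $f$ with $c$ gives $\sigma^{f,c}\in\Omega_t$.

The \emph{hazard} of colour $c$ at $u$ is
\[
 r_u^t(c)=\sum_{s\le t:\ e_s=uv}\frac{\one[c\in A_v^s]}{\max\{Z_s,\alpha^2k/4\}} ,
\]
whether or not $c$ survives at $u$. Let $W_t$ be the maximum of the \emph{test functions}
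\begin{equation}\label{eq:tests}
 r_u^s(c)-r_u^s(c'),\qquad 1-\frac{2|A_u^s\cap A_v^s|}{\alpha^2k},
\end{equation}
over all $s\le t$, colours $c,c'$ and vertices $u\ne v$. Put $W_t=\infty$ if one of $L_1,\dots,L_t$ is empty. Then $W_1=0$, and $W_t$ is nondecreasing and is determined before $e_t$ is coloured. If $W_t\le1/2$, then $Z_s\ge\alpha^2k/4$ for $s\le t$, and $W_{t+1}\le W_t+K/k$. Let $\tau$ be the largest $t\le M$ with $W_t\le4\delta$.

\begin{lemma}[Gradients]\label{lem:gradient}
Every test function $\varphi$ and every $\sigma\in\Omega_M$ satisfy
\[
 \max_{(f,c)}|\varphi(\sigma)-\varphi(\sigma^{f,c})|\le K/k,\qquad
 \sum_{(f,c)}(\varphi(\sigma)-\varphi(\sigma^{f,c}))^2\le K.
\]
\end{lemma}

\begin{lemma}[Consequences of equal hazards]\label{lem:hazard}
For $t\le\tau$, all hazards are at most $\log(1/\alpha)+8\delta/\alpha$. With probability at least $1-n^2e^{-k/K}$, we have $|A_u^t\cap A_v^t|\ge\alpha^2k/2$ for all $u\ne v$ and $t\le\tau$.
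\end{lemma}

\begin{theorem}[Poincar\'e inequality]\label{thm:poincare}
Let $F$ be a function of the run that vanishes whenever $W_M\ge3\delta$. Then
\[
 \Var F\le\frac Kk\sum_{\sigma\in\Omega_M}P_M(\sigma)\sum_{(f,c)}\bigl(F(\sigma)-F(\sigma^{f,c})\bigr)_+^2 .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:success}, assuming these three results]
We show by induction on $M$ that $\Prb(W_M>\delta)\le\varepsilon:=5n^4e^{-\sqrt k/K}$. We may assume $\varepsilon\le1/2$, since otherwise the theorem is trivial. The induction hypothesis then gives $\Prb(W_M\le2\delta)\ge1/2$.

Fix $\varphi=r_u^s(c)-r_u^s(c')$ and put $\psi=\max\{\varphi,W_M-2\delta\}$, with $\psi=\infty$ on failure. Exchanging $c$ and $c'$ preserves the law of the run and $W_M$, and negates $\varphi$. Hence $\Prb(\psi\le0)\ge1/4$.

For $0\le x<x+y\le\delta$, apply Theorem~\ref{thm:poincare} to
\[
 F=-\min\{1,(x+y-\psi)_+/y\}.
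\]
Its variance is at least $\frac14\Prb(\psi\ge x+y)$. A move can decrease $F$ only if $\psi(\sigma)>x$. The decrease is then at most $1/y$ times the change in a test function attaining the maximum that defines $\psi(\sigma)$. By Lemma~\ref{lem:gradient},
\[
 \Prb(\psi\ge x+y)\le\frac{K}{ky^2}\,\Prb(\psi\ge x).
\]
Take $y$ to be a large constant multiple of $k^{-1/2}$ and iterate. This gives $\Prb(\psi\ge\delta)\le e^{-\sqrt k/K}$.

There are at most $4n^4$ distinct choices of $\varphi$. If $\psi<\delta$ for all of them, then $\tau=M$ and all tests of the first type in~\eqref{eq:tests} are below $\delta$. Outside the exceptional event of Lemma~\ref{lem:hazard}, those of the second type are nonpositive. Thus $W_M\le\delta$, which completes the induction.
\end{proof}

\subsection{Proofs of the auxiliary lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:gradient}]
The size $|A_u^s\cap A_v^s|$ changes only under the $O(k^2)$ moves at edges meeting $\{u,v\}$, and then by at most one. This deals with tests of the second type.

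Now consider $r_u^s(c)$. Each of the $O(k^2)$ moves at an edge containing $u$ changes no numerator and changes each denominator by at most one, so its effect is $O(1/k)$. Any other move with nonzero effect is at an edge meeting a neighbour of $u$, and alters at most two summands. There are $O(k^2)$ such moves whose old or new colour is $c$, each with effect $O(1/k)$. The remaining $O(k^3)$ have effect $O(1/k^2)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hazard}]
Fix $u$ and a colour $c_0$, and put $D^s(c)=r_u^s(c)-r_u^s(c_0)$. If $s\le\tau$ and $u\in e_s$, then the hazard increments at step $s$ sum to one over $A_u^s$. Therefore
\[
 r_u^t(c_0)=\sum_{s\le t:\,u\in e_s}\frac1{|A_u^s|}
 -\sum_c\ \sum_{s\le t:\,u\in e_s}\frac{\one[c\in A_u^s]}{|A_u^s|}\bigl(D^s(c)-D^{s-1}(c)\bigr).
\]
The first sum is at most $\log(1/\alpha)$. For fixed $c$, the coefficient $\one[c\in A_u^s]/|A_u^s|$ increases, to at most $1/(\alpha k)$, until it drops to zero. As $|D^s(c)|\le4\delta$, summation by parts bounds each inner sum by $8\delta/(\alpha k)$ in absolute value. This proves the first assertion.

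For the second, fix $u\ne v$ and consider
\[
 \sum_{c\in A_u^t\cap A_v^t}\ \prod_{s<t:\ e_s\cap\{u,v\}\ne\varnothing}\Bigl(1-\frac{\one[c\in L_s]}{Z_s}\Bigr)^{-1},
\]
stopped after step $\tau$. This is a martingale with initial value $k$. By the first assertion, each product is at most $\frac32\alpha^{-2}$ if $\delta$ is small. There are at most $2\Delta$ steps at which it can change, each time by $O(1)$. By Azuma's inequality it stays above $3k/4$ with probability at least $1-e^{-k/K}$, and then $|A_u^t\cap A_v^t|\ge\alpha^2k/2$.
\end{proof}

\section{The Poincar\'e inequality}\label{sec:poincare}

A \emph{flow} on $\Omega_t$ is an antisymmetric function $J_t(\sigma,\sigma')$ supported on pairs that differ by a move. Along the run, put
\[
 \xi_t(f,c)=\frac{J_t(\sigma,\sigma^{f,c})}{P_t(\sigma)},\qquad S_u^t(c)=\sum_{f\ni u}\xi_t(f,c),
\]
where $\xi_t(f,c)=0$ if $(f,c)$ is not a move. In particular $S_u^t(c)=0$ once $c$ has been used at $u$.

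Fix $F$ as in Theorem~\ref{thm:poincare}, and let $H_t$ be the conditional expectation of $F-\E F$ after $t$ steps. When discussing step $t$, we write $e_t=uv$, $L=L_t$, $Z=Z_t$, and $b$ for the colour chosen. We use $\av{\cdot}$ for the average over $L$, and define the following functions on $L$, all determined before $b$ is chosen:
\[
 X=S_u^{t-1},\qquad Y=S_v^{t-1},\qquad h(b)=H_t-H_{t-1},\qquad s=X+Y+\tfrac{Z-1}Zh.
\]
Note that $\av h=0$.

\subsection{Proof modulo lemmas}

\begin{lemma}[Exact flow]\label{lem:flow}
There are flows $J_t$ such that, on every run with $Z_1,\dots,Z_t\ge2$, we have $\sum_{f,c}\xi_t(f,c)=H_t$ and
\begin{align}
 \xi_t(f,c)&=\tfrac Z{Z-1}\one[b\ne c]\,\xi_{t-1}(f,c)
   &&\text{if $f$ precedes and meets $e_t$, and $c\in L$},\label{eq:old}\\
 \xi_t(e_t,c)&=\frac{s(b)-s(c)}{Z-1}&&\text{if $c\in L$},\label{eq:new}
\end{align}
while all other values of $\xi$ are unchanged at step $t$.
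\end{lemma}

\begin{lemma}[Energy]\label{lem:energy}
These flows satisfy $\E\bigl[\one[\tau=M]\sum_{f,c}\xi_M(f,c)^2\bigr]\le(K/k)\Var F$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:poincare}, assuming Lemmas~\ref{lem:flow} and~\ref{lem:energy}]
Wherever $F\ne0$, all lists are large. By Lemma~\ref{lem:flow} and antisymmetry,
\[
 \Var F=\E[FH_M]=\sum_{\sigma,\sigma'}J_M(\sigma,\sigma')F(\sigma)
 =\sum_{\sigma,\sigma'}J_M(\sigma,\sigma')\bigl(F(\sigma)-F(\sigma')\bigr)_+ .
\]
In a nonzero term of the last sum, one of $\sigma,\sigma'$ has $W_M<3\delta$. Lemma~\ref{lem:gradient} then gives $\tau=M$ at $\sigma$. The theorem follows from Cauchy--Schwarz and Lemma~\ref{lem:energy}.
\end{proof}

\subsection{Constructing the flow}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
Start with $J_0=0$. Suppose that $\sigma$ and $\sigma'=\sigma^{f,c}$ in $\Omega_{t-1}$ give $e_t$ the lists $L$ and $L'$. Put
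\[
 J_t\bigl((\sigma,b),(\sigma',b)\bigr)=\frac{J_{t-1}(\sigma,\sigma')}{|L\cap L'|}\qquad(b\in L\cap L').
\]
For distinct $b,c\in L$, put
\[
 J_t\bigl((\sigma,b),(\sigma,c)\bigr)=\frac{P_{t-1}(\sigma)}Z\cdot\frac{s(b)-s(c)}{Z-1}.
\]
These formulae cover all moves on $\Omega_t$ and are antisymmetric. If $f$ is disjoint from $e_t$, then $L'=L$. Otherwise $L\cap L'=L\setminus\{c\}$. As $P_t(\sigma,b)=P_{t-1}(\sigma)/Z$, the stated recursion follows.

An earlier edge meets $e_t$ in at most one vertex. Hence~\eqref{eq:old} changes $\sum\xi$ by
\[
 \frac1{Z-1}\sum_{c\in L}\bigl((X+Y)(c)-(X+Y)(b)\bigr).
\]
The terms~\eqref{eq:new} cancel this change and add $h(b)-\av h=H_t-H_{t-1}$.
\end{proof}

\subsection{Stability of the flow}

\begin{proof}[Proof of Lemma~\ref{lem:energy}]
As $\log(1/\alpha)<R_*$, by~\eqref{eq:Rstar} we can fix $\eta>0$ and $R$ with
\[
 \log(1/\alpha)<R<\int_0^\infty\frac{dw}{1+\eta-w+w^2}.
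\]
The solution of $w'=-(1+\eta-w+w^2)$ with $w(R)=0$ is then smooth and nonnegative on $[0,R]$. It satisfies
\begin{equation}\label{eq:w}
 w'+w=-\eta-(1-w)^2,\qquad w'-w=-\eta-(1+w^2).
\end{equation}
For small $\delta$, Lemma~\ref{lem:hazard} keeps all hazards in $[0,R]$ up to time $\tau$. The constants in this proof do not depend on $\delta$. Put
\[
 \mathcal V_t=\sum_{u,c}w(r_u^t(c))S_u^t(c)^2,\qquad
 \mathcal D=\E\sum_{t\le\tau}\av{X^2+Y^2+h^2}.
\]
Orthogonality of martingale increments gives $\E\sum_{t\le\tau}\av{h^2}\le\Var F$. For $t\le\tau$ we have $Z\ge\alpha^2k/4$.

\medskip\noindent\textbf{Individual moves.}
By~\eqref{eq:new}, the conditional mean of $\sum_c\xi_t(e_t,c)^2$ is at most $K\av{s^2}/k$. Each later adjacent edge multiplies a conditional second moment by at most $Z/(Z-1)$, and there are at most $2\Delta$ such edges. Thus
\begin{equation}\label{eq:moves}
 \sum_f\max_t\ \E\Bigl[\one[t\le\tau]\sum_c\xi_t(f,c)^2\Bigr]\le\frac Kk\,\mathcal D .
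\end{equation}
It remains to show that $\mathcal D\le K\Var F$. We do this by computing the drift of $\mathcal V_t$ at a step $t\le\tau$.

\medskip\noindent\textbf{Vertices outside the new edge.}
At $z\notin e_t$ the hazards are unchanged. By~\eqref{eq:old}, the increment of $S_z(c)$ has conditional mean zero and variance at most
\[
 \frac Kk\bigl(\xi_{t-1}(uz,c)^2+\xi_{t-1}(vz,c)^2\bigr).
\]
Each edge occurs here for at most $2\Delta$ values of $t$. By~\eqref{eq:moves}, the total contribution of these terms to $\E\mathcal V_\tau$ is at most $K\mathcal D/k$.

\medskip\noindent\textbf{The ends of the new edge.}
At $u$, only the terms with $c\in L$ change. Their hazards increase by $1/Z$, and
\[
 S_u^t(c)=\one[b\ne c]\Bigl(X(c)+\frac{X(c)-s(c)+s(b)}{Z-1}\Bigr).
\]
Let $w_u,w_u'$ be the values of $w,w'$ at the current hazard of some fixed colour at $u$. They differ by $O(\delta)$ from the values for any other colour. Expanding the square and averaging over $b$, the drift at $u$ is
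\[
 (w_u'+w_u)\av{X^2}-2w_u\av{X(s-\av s)}+O(\delta+1/k)\av{X^2+Y^2+h^2}.
\]
Write $\tilde X=X-\av X$ and $\tilde Y=Y-\av Y$, so that $s-\av s=\tilde X+\tilde Y+\frac{Z-1}Zh$. Add the corresponding expression at $v$. By~\eqref{eq:w}, the main terms not involving $h$ sum to
\begin{multline*}
 -\eta\av{X^2+Y^2}-(1-w_u)^2\av X^2-(1-w_v)^2\av Y^2\\
 -\av{(w_u\tilde X+\tilde Y)^2}-\av{(w_v\tilde Y+\tilde X)^2}
 \ \le\ -\eta\av{X^2+Y^2}.
\end{multline*}
The main terms involving $h$ are at most $\frac\eta4\av{X^2+Y^2}+K\av{h^2}$. For small $\delta$, the drift at $u$ and $v$ together is therefore at most
\[
 -\tfrac\eta2\av{X^2+Y^2+h^2}+K\av{h^2}.
\]

The event $t\le\tau$ is determined before step $t$, so we may sum these drifts to obtain
\[
 0\le\E\mathcal V_\tau\le-\Bigl(\frac\eta2-\frac Kk\Bigr)\mathcal D+K\Var F .
\]
Hence $\mathcal D\le K\Var F$, and~\eqref{eq:moves} proves the lemma.
\end{proof}

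\part{Failure below the threshold}

Section~\ref{sec:failure} reduces the theorem to two tasks: creating a small bias, which is done in Section~\ref{sec:mode}, and amplifying it, which is done in Section~\ref{sec:amplify}.

\section{The failure theorem and handoff}\label{sec:failure}

\begin{theorem}[Failure]\label{thm:failure}
Fix $1<\gamma<\gamma_*$ and let $k\le\gamma\Delta$. There is an ordered simple bipartite graph, with at most $\Delta^K$ vertices and maximum degree at most $\Delta$, on which random greedy edge colouring fails with probability at least $1-1/\Delta$.
\end{theorem}

If $k<\Delta$ then a star suffices, so assume $k\ge\Delta$. Put $\alpha=1-1/\gamma$ and $\Lambda=\log k$. Then $\alpha<e^{-R_*}<0.0891$, and we may use degrees up to $(1-\alpha)k$. Our graphs will be random, but independent of the colouring.

A \emph{pool} is a set $V$ of vertices on one side of the bipartition whose palettes have the same size. Its \emph{profile} $p(c)$ is the proportion of these palettes containing $c$, and $p(A)=\sum_{c\in A}p(c)$. The pool is \emph{regular} if, for a uniform $v\in V$,
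\[
 \Var\Bigl(\sum_{c\in A_v}\omega_c\Bigr)\le\Lambda^{-32}k^2\qquad\text{for all }\omega\in[-1,1]^k .
\]
The profile has an \emph{$(a,g)$-gap} if, for some $y>0$, at least $ak$ colours have $p(c)\le y$ and at least $ak$ colours have $p(c)\ge ye^g$. It is \emph{degenerate} if at least $k/10$ colours have $p(c)\le\Lambda^{-3}$.

\begin{theorem}[Handoff]\label{thm:handoff}
There is a random ordered bipartite graph, with at most $k^K$ vertices and maximum degree at most $(1-\alpha-1/K)k$, containing a specified set $V$ of at least $k^{20}$ vertices with the following property. With probability $1-o(1)$ the algorithm colours the graph, and $V$ ends as a regular pool whose profile is nondegenerate and has a $(0.4,\Lambda^{-21})$-gap.
\end{theorem}

In the next two lemmas we condition on the run so far, and $V$ is a regular pool with profile $p$ and $k^{10}\le|V|\le k^K$. Put $m_0=\lfloor k/8\rfloor$.

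\begin{lemma}[Amplification]\label{lem:amplify}
Suppose that $p$ is nondegenerate, and define $\theta>0$ by $\sum_ce^{-\theta p(c)}=m_0$. Add a set $V'$ of $\lfloor\Lambda^{-32}|V|/4\rfloor$ new vertices, joining each in turn to $k-m_0$ distinct random vertices of $V$. With probability $1-O(1/k)$, no vertex of $V$ gains more than $\Lambda^{-32}k$ edges, and either the algorithm fails or $V'$ is a regular pool whose profile $p'$ satisfies
\[
 \sum_c|p'(c)-e^{-\theta p(c)}|\le K\Lambda^{-26}k .
\]
\end{lemma}

\begin{lemma}[Final step]\label{lem:final}
Suppose that $p$ is degenerate and that the palettes in $V$ have size $m_0$. There is a random bipartite extension, not depending on $p$, on which the algorithm fails with probability $1-o(1)$. It adds at most $k$ vertices, each of degree at most $0.91k+1$, and at most one edge at each vertex of $V$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:failure}, assuming these three results]
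Start with the handoff pool and apply Lemma~\ref{lem:amplify} up to $J=\lceil500\log\Lambda\rceil$ times, always to the newest pool. All pools have at least $k^{19}$ vertices. We claim that, on the events described above, either the algorithm fails or one of the profiles is degenerate.

Suppose that successive profiles $p,p'$ are nondegenerate and that $p$ has an $(a,g)$-gap at $y$, where $a\ge0.39$ and $g\ge\Lambda^{-21}$. Put $y'=e^{-\theta y}$. The low colours of $p$ have $e^{-\theta p(c)}\ge y'$, so $ay'\le1/8$ and hence $\theta y\ge\log3$. The high colours therefore have
\[
 e^{-\theta p(c)}\le y'e^{-\theta yg}\le y'3^{-g}.
\]
For all but $k/\Lambda$ colours, $p'(c)$ is within $K\Lambda^{-25}$ of $e^{-\theta p(c)}$. Nondegeneracy of $p'$ then forces $y'3^{-g}\ge\Lambda^{-3}/2$. So $p'$ has an $(a-1/\Lambda,g')$-gap with
\[
 g'\ge g\log3-K\Lambda^{-22}\ge1.05g .
\]
A nondegenerate profile cannot have a $(0.39,g)$-gap with $g>3\log\Lambda$. This proves the claim.

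Now choose the number of applications uniformly from $\{1,\dots,J\}$ and finish with the extension in Lemma~\ref{lem:final}. If a degree bound is violated, replace the graph by the empty graph. The algorithm fails with probability at least $1/(2J)$, so the same holds for some fixed ordered graph. Take $k$ disjoint copies of it.
\end{proof}

We will verify regularity using the following observation. Suppose that $n'\ge k$ vectors $z_i\in\mathbb R^k$ satisfy $\|z_i\|_2^2\le Kk$ and $|z_i\cdot z_j|\le Kk^{0.6}$ for $i\ne j$. Bounding the norm of their Gram matrix by its row sums gives
\begin{equation}\label{eq:gram}
 \frac1{n'}\sum_i(\omega\cdot z_i)^2\le Kk^{1.6}\qquad\text{for all }\omega\in[-1,1]^k .
\end{equation}

\section{The unstable mode}\label{sec:mode}

This section proves Theorem~\ref{thm:handoff}. Besides the inequalities of Azuma and Chernoff, we use two standard facts.
\begin{itemize}
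\item If a function $f$ of a uniform permutation of $s$ objects changes by at most $a$ under any transposition, then $\E e^{\theta(f-\E f)}\le e^{\theta^2a^2s}$ for all real $\theta$~\cite{McDiarmid}.
\item Consider a sequence of martingales starting at zero. If the sum of the conditional variances of the increments tends to $1$ in probability, and the sum of their fourth moments tends to $0$, then the final value is asymptotically standard normal~\cite[Chapter~3]{HH}.
\end{itemize}

\subsection{The construction}

Since $\log(1/\alpha)>R_*$, we can fix $\varphi\in(2\pi/3,\pi)$ with $\varphi/\sin\varphi<\log(1/\alpha)$. For a large even integer $\ell$, put
\[
 \vartheta=\frac\varphi{\ell-1},\qquad h_0=\frac{\sin\vartheta}{\sin(\varphi+\vartheta)},\qquad
 \lambda_0=\frac{\sin\varphi}{\sin(\varphi+\vartheta)}.
\]
As $\ell\to\infty$ we have $\ell h_0\to\varphi/\sin\varphi$ and $(\log\lambda_0)/h_0\to-\cos\varphi>1/2$. We can therefore fix $\ell$ and a rational number $q=q_1/q_2\in(0,1)$ such that
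\begin{equation}\label{eq:params}
 \log(1/q)>h_0,\qquad q^\ell>\alpha,\qquad\lambda_0^2q>1 .
\end{equation}
Put $g_j=q_1^{\ell-1-j}q_2^j$ for $0\le j<\ell$, and $g=\prod_jg_j$, and $d=\lfloor(1-q)k/q_2^{\ell-1}\rfloor$. Let $N=k^{K_0}$ for a large integer constant $K_0$. Define $s_0=N$ and $s_{T+1}=\lfloor qs_T\rfloor$, so that $s_T=Nq^T+O(1)$.

There are vertex classes $V_0,V_1,\dots$, each consisting of $g$ labelled sets called \emph{atoms}. In \emph{stage} $T=0,1,\dots$, the class $V_i$ has \emph{age} $j=T-i$, and it is \emph{active} if $0\le j<\ell$. Its atoms then have size $g_js_T$. To maintain this, we retire $O(1)$ vertices from each atom between stages; they keep their edges and play no further part. We divide the atoms of the class into $g_j$ \emph{groups}, each containing $gs_T$ vertices.

The \emph{partner} of a class of age $j$ is the class of age $\ell-1-j$. For each group $X$ of a class and each group $Y$ of its partner, we perform $d$ consecutive \emph{rounds}. A round adds a uniformly random perfect matching between $X$ and $Y$. If a matched pair is already adjacent, we call it a \emph{repeat}, and instead join each of its vertices to a new leaf. If the partner would have negative index, then $Y$ is a new set of leaves in every round. The division into groups and the order of the rounds depend only on ages and labels.

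A vertex of age $j$ gains $dg_{\ell-1-j}=(1-q)q^jk+O(1)$ edges during the stage. Its palette thus goes from size $q^jk+O(1)$ to $q^{j+1}k+O(1)$, and~\eqref{eq:params} gives the required degree bound. The indices of partners have opposite parity, so the graph is bipartite.

\subsection{Proof modulo lemmas}

Let $P$ be an atom or group whose palettes have size $m$. Write $\mu_P$ for their empirical distribution and $U_m$ for the uniform distribution on $m$-sets of colours, and put $\nu_P=\mu_P-U_m$. For a signed measure $\nu$ on sets of colours, define
\[
 \nu[I]=\nu\{A:I\subseteq A\},\qquad\|\nu\|=\max_I|\nu[I]| .
\]
The \emph{bias} of $P$ is $x_P(c)=(k/m)\,\nu_P[\{c\}]$. The bias of a group is the average of those of its atoms, and new atoms and leaves have bias zero. The \emph{linear recursion} acts in each round, simultaneously on the atoms $P$ of both groups, by
\begin{equation}\label{eq:linear}
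 x_P\longleftarrow x_P-\frac{x_Y}{m-1},
\end{equation}
where $Y$ is the group opposite to $P$.

\begin{lemma}[Linear growth]\label{lem:growth}
There is $\lambda\in[\lambda_0,K]$ such that the following hold under~\eqref{eq:linear}. A unit change to an atom in stage $T'$ changes each atom in stage $T\ge T'$ by at most $K\lambda^{T-T'}$. If $T'=0$ and $T\ge3\ell$, then it changes each active atom of positive age at the start of stage $T$ by at least $\lambda^T/K$ in absolute value.
\end{lemma}

Put
\[
 \sigma_T=\lambda^TN^{-1/2},\qquad
 \varepsilon_T=\Lambda^2\sigma_T+k^3s_T^{-1/2},\qquad
 \delta_T=\Lambda\varepsilon_T+k^{-1/3}.
\]
Let $T_*=\Theta(\Lambda)$ be the least $T$ with $\sigma_T\ge\Lambda^{-20}$. We end the construction at the start of stage $T_*$, and take $V$ to be an atom of age $1$. Since $\lambda_0^2q>1$, there is a constant $\rho<1$ such that, if $K_0$ is large enough, all $T\le T_*$ satisfy
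\begin{equation}\label{eq:scales}
 s_T^{-1/2}\le K\rho^T\sigma_T,\qquad s_T\ge k^{20},\qquad\varepsilon_T\le K\Lambda^{-18}.
\end{equation}
A state in stage $T$ is \emph{controlled} if all atoms $P$ and all distinct vertices $u,v$ of the active classes satisfy
\begin{equation}\label{eq:control}
 \|x_P\|_\infty\le\Lambda\sigma_T,\qquad\|\nu_P\|\le\varepsilon_T,\qquad
 |A_u\cap A_v|=(1\pm\delta_T)m_um_v/k .
\end{equation}
We stop the analysis at the first uncontrolled state, and set all later martingale increments to zero.

In an \emph{ideal} round, every matched pair independently deletes a uniform common colour from its two palettes, even if it is a repeat. We couple the actual and ideal rounds so that they differ only at repeats. A superscript $+$ denotes the outcome of an ideal round.

\begin{lemma}[One round]\label{lem:round}
Consider an ideal round from a controlled state in stage $T$. Let $P$ be an atom taking part, with palette size $m$ and opposite group $Y$. Each $u\in P$ loses each $c\in A_u$ with probability $1/m+O(\varepsilon_T/k)$. Moreover, for $|I|\le m$,
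\begin{align}
 \E\nu_P^+[I]&=\Bigl(1-\frac{|I|}m\Bigr)\nu_P[I]+O\Bigl(\frac{|I|\varepsilon_T}{k\Lambda}\Bigr),\label{eq:moments}\\
 \E x_P^+(c)&=x_P(c)-\frac{x_Y(c)}{m-1}+O(\varepsilon_T^2/k).\label{eq:bias}
\end{align}
\end{lemma}

Let $\hat x$ start at zero and evolve by~\eqref{eq:linear}, with the noise $x_P^+-\E x_P^+$ added in each round.

\begin{lemma}[Noise]\label{lem:noise}
With probability $1-o(1)$, we have $\|\hat x_P\|_\infty\le\Lambda\sigma_T/2$ for all atoms throughout each stage $T$. If the analysis is stopped with probability $o(1)$, then for distinct colours $c,c'$ the final value of $\hat x_V(c)-\hat x_V(c')$ is asymptotically normal, with mean zero and standard deviation $\Theta(\sigma_{T_*})$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:handoff}, assuming Lemmas~\ref{lem:growth}--\ref{lem:noise}]
We show that with probability $1-o(1)$ every bound in~\eqref{eq:control} continues to hold, up to and including the state at which the analysis would stop. It follows that it never stops.

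There are $O(k\Lambda)$ rounds, each with at most $k$ repeats in expectation. We may therefore assume that there are at most $k^3$ repeats in all. Together with retirements, they perturb each $\nu_P[I]$ by $O(k^3/s_T)=O(\varepsilon_T^2)$ per stage.

\medskip\noindent\textbf{Biases.}
By~\eqref{eq:bias}, the difference $x-\hat x$ obeys the linear recursion with a total forcing of $O(\varepsilon_T^2)$ in stage $T$. By~\eqref{eq:scales},
\[
 \varepsilon_T^2/\sigma_T\le K(\Lambda^4\sigma_T+k^6s_T^{-1/2})\le K\Lambda^{-16}.
\]
Lemma~\ref{lem:growth} now gives
\begin{equation}\label{eq:close}
 \|x_P-\hat x_P\|_\infty\le K\sigma_T\sum_{T'\le T}\varepsilon_{T'}^2/\sigma_{T'}=o(\sigma_T).
\end{equation}
With Lemma~\ref{lem:noise}, this preserves the first bound in~\eqref{eq:control}.

\medskip\noindent\textbf{Higher moments.}
Apply bounded differences first to the colours given the matching, and then to the matching. This shows that $|\nu_P^+[I]-\E\nu_P^+[I]|\le ks_T^{-1/2}$, except with probability $e^{-k^2/K}$. We may assume this for all rounds and all $2^k$ sets $I$.

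An atom starts with $\nu_P=0$ and takes part in at most $k$ rounds, spread over $\ell$ stages. The damping factor in~\eqref{eq:moments} absorbs the factor $|I|$ in the error term. Hence
\[
 \|\nu_P\|\le K\bigl(\varepsilon_T/\Lambda+k^2s_T^{-1/2}+\varepsilon_T^2\bigr)=o(\varepsilon_T).
\]

\medskip\noindent\textbf{Intersections.}
For $c\in A_u$, let $y_u(c)$ be the reciprocal of the product, over the rounds so far, of the conditional probabilities that $u$ keeps $c$. Put $y_u(c)=0$ for $c\notin A_u$. Each $y_u(c)$ is a martingale. In any round, $u$ is in a repeat with probability at most $k/s_T$, so Lemma~\ref{lem:round} gives
\begin{equation}\label{eq:y}
 y_u(c)=\bigl(1+O(\varepsilon_T)\bigr)\frac k{m_u}\one[c\in A_u].
\end{equation}
Two given vertices both lose $c$ in a given round with probability $O(k^{-2})$, since they are matched to each other with probability at most $1/s_T$. Thus $y_u\cdot y_v$ has drift $O(1/k)$ and increments $O(1)$ in each of at most $2k$ rounds. By Azuma's inequality and a union bound, we may assume that always
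\begin{equation}\label{eq:ypairs}
 \Bigl|\sum_cy_u(c)-k\Bigr|\le k^{0.6},\qquad|y_u\cdot y_v-k|\le k^{0.6}\quad(u\ne v).
\end{equation}
With~\eqref{eq:y}, this gives the third bound in~\eqref{eq:control} with relative error $O(\varepsilon_T+k^{-0.4})=o(\delta_T)$.

\medskip\noindent\textbf{The final pool.}
By~\eqref{eq:ypairs}, we can apply~\eqref{eq:gram} to the vectors $y_u-\one$ for $u\in V$. By~\eqref{eq:y}, the standard deviations in the definition of regularity are then at most $K(k^{0.8}+\varepsilon_{T_*}k)\le\Lambda^{-16}k$. The profile is $(q+o(1))(1+x_V)$, with the first factor independent of the colour, so it is nondegenerate.

Finally, by Lemma~\ref{lem:noise},~\eqref{eq:close} and the symmetry of the colours, the expected number of pairs with $|x_V(c)-x_V(c')|\le\Lambda^{-1/2}\sigma_{T_*}$ is $o(k^2)$. So with probability $1-o(1)$ no interval of this length contains $k/6$ of the biases. Comparing the colours of ranks about $0.4k$ and $0.6k$ gives the required gap.
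\end{proof}

\subsection{Proofs of the auxiliary lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
Multiply the biases in $V_i$ by $(-1)^i$. This changes the minus sign in~\eqref{eq:linear} to a plus, so all coefficients are nonnegative. Their sums over any one stage are bounded. For $T\ge\ell-1$, stage $T$ acts on the atoms of ages $1,\dots,\ell-1$ by a matrix $\mathsf M$ that does not depend on $T$.

An atom of age $j\le\ell-2$ passes its value to itself, now of age $j+1$, with coefficient at least $1$. An atom of age $j$ also passes its value to every atom of its partner, now of age $\ell-j$, with coefficient at least $1/K$. On ages, these transitions include the cycle $1\to2\to\dots\to\ell-1\to1$ and a loop at $\ell/2$, and the loop joins all labels. So all entries of $\mathsf M^{2\ell}$ lie in $[1/K,K]$.

Let $\lambda$ be the Perron eigenvalue of $\mathsf M$. Its left and right eigenvectors have entries within constant factors of each other. Hence the entries of $\mathsf M^T$ are at most $K\lambda^T$, and at least $\lambda^T/K$ for $T\ge2\ell$. A change made to $V_0$ in stage $0$ persists until stage $\ell-1$, so both assertions follow.

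To see that $\lambda\ge\lambda_0$, give the atoms of age $j$ the value $f_j=\sin(j\vartheta)\ge0$. Values only increase during a stage, and each atom accumulates $\sum1/(m-1)=\log(1/q)+O(1/k)\ge h_0$. An atom of age $j\le\ell-2$ therefore ends the stage with value at least
\[
 f_j+h_0f_{\ell-1-j}=\sin(j\vartheta)+h_0\sin(\varphi-j\vartheta)=\lambda_0\sin((j+1)\vartheta).
\]
Thus $\mathsf Mf\ge\lambda_0f$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Write $\varepsilon=\varepsilon_T$, let $m'$ be the palette size in $Y$, and put $z=mm'/k\ge\alpha^2k$. Fix an integer $t\ge\max\{4,3K_0\}$, so that $\delta_T^t+k^{-t/2}\le K\varepsilon^2$. Define
\[
 \Pi(Z)=\frac1z\sum_{j<t}(1-Z/z)^j,\qquad\text{so that}\qquad Z\Pi(Z)=1-(1-Z/z)^t .
\]
Below, $Z=|A\cap A'|$. For palettes $A$ in $P$ and $A'$ in $Y$, the third bound in~\eqref{eq:control} gives $1/Z=\Pi(Z)+O(\varepsilon^2/k)$.

If instead $A$ is fixed, $c\in A$ and $A'\sim U_{m'}$, then $Z$ is hypergeometric with mean $z$. By symmetry,
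\begin{equation}\label{eq:uniform}
 \E\bigl[\one[c\in A']\Pi(Z)\bigr]=\frac{\E[Z\Pi(Z)]}m=\frac{1+O(k^{-t/2})}m .
\end{equation}
Hence a vertex with palette $A$ loses $c\in A$ with probability
\[
 \frac1m+\phi_c(A)+O(\varepsilon^2/k),\qquad
 \phi_c(A)=\int\one[c\in A']\,\Pi(Z)\,d\nu_Y(A').
\]
Expanding powers of $Z=\sum_i\one[i\in A]\one[i\in A']$ expresses $\phi_c$ as a linear combination of the functions $\one[I'\subseteq A]$. The absolute values of the coefficients sum to at most $K\|\nu_Y\|/k\le K\varepsilon/k$. This proves the first assertion.

It also shows that the integral of $\one[I\subseteq A]\phi_c(A)$ against $\nu_P$ is $O(\varepsilon^2/k)$. As $U_{m-1}[I]=(1-|I|/m)U_m[I]$, we obtain
\[
 \E\nu_P^+[I]=\Bigl(1-\frac{|I|}m\Bigr)\nu_P[I]
 -\sum_{c\in I}\int\one[I\subseteq A]\phi_c(A)\,dU_m(A)+O(|I|\varepsilon^2/k).
\]
For $I=\{c\}$, apply~\eqref{eq:uniform} with the roles of $A,A'$ exchanged. The integral is $x_Y(c)/k+O(\varepsilon^2/k)$, and multiplying by $k/(m-1)$ gives~\eqref{eq:bias}.

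For general $I$ it suffices to show that $\int|\phi_c|\,dU_m\le K\varepsilon/(k\Lambda)$. The term $j=0$ of $\Pi$ contributes $x_Y(c)/m$ to $\phi_c$, and $|x_Y(c)|\le\varepsilon/\Lambda$. Put $\bar a_i=\one[i\in A]-m/k$, so that $Z-z=\sum_{i\in A'}\bar a_i$. A term with $j\ge1$ contributes
\[
 \pm z^{-j-1}\sum_{i_1,\dots,i_j}\nu_Y[\{c,i_1,\dots,i_j\}]\,\bar a_{i_1}\cdots\bar a_{i_j}.
\]
Under $U_m$, a product of $2j$ variables $\bar a_i$ with distinct indices has mean $O(1/k)$, by comparing sampling with and without replacement. Only an $O(1/k)$ fraction of the index sequences have a repetition. So this term has mean square $O(\varepsilon^2/k^3)$, which proves~\eqref{eq:moments}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:noise}]
Fix a colour $c$. At any fixed time in stage $T$, the value $\hat x_P(c)$ is a sum of martingale increments $\Xi$, one for each round so far. For a round in stage $T'$, the increment is the centred version of
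\begin{equation}\label{eq:increment}
 \sum_{uv\text{ matched}}(\beta_u+\beta_v)\one[uv\text{ takes }c].
\end{equation}
Here the weights are deterministic, constant on atoms and zero on leaves. By Lemma~\ref{lem:growth}, they are bounded by $\beta=K\lambda^{T-T'}/s_{T'}$.

Given the matching, the indicators are independent and have means $O(1/k)$. The conditional mean of~\eqref{eq:increment} changes by $O(\beta/k)$ under a transposition. Consequently, given the earlier rounds,
\begin{equation}\label{eq:mgf}
 \E e^{\theta\Xi}\le\exp(K\theta^2\beta^2s_{T'}/k)\qquad(|\theta|\beta\le1).
\end{equation}
Each stage has $O(k)$ rounds, and~\eqref{eq:scales} gives $\sum_{T'\le T}\lambda^{2(T-T')}/s_{T'}\le K\sigma_T^2$. Thus
\[
 \E e^{\theta\hat x_P(c)}\le e^{K\theta^2\sigma_T^2}\qquad(|\theta|\le\Lambda/\sigma_T).
\]
It follows that $\Prb(|\hat x_P(c)|>\Lambda\sigma_T/2)\le2e^{-\Lambda^2/K}$. A union bound proves the first assertion.

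For the second, take $T=T_*$ and $P=V$, and replace each indicator in~\eqref{eq:increment} by the difference of those for $c$ and $c'$. By~\eqref{eq:control}, a uniform pair from two opposite atoms takes any given colour with probability $(1+o(1))/k$. Splitting the variance according to the matching, the conditional variance of the increment in a round between $X$ and $Y$ is therefore
\[
 \frac{2+o(1)}{k|X|}\sum_{u\in X,\,v\in Y}(\beta_u+\beta_v)^2+O(\beta^2s_{T'}/k^2).
\]
The error terms sum to $O(\sigma_T^2/k)$. Up to their common factor $1+o(1)$, the main terms are deterministic, and they sum to $O(\sigma_T^2)$. In stage $0$ the set $Y$ consists of leaves, and $|\beta_u|\ge\lambda^T/(KN)$ on $X$ by Lemma~\ref{lem:growth}. So this stage alone contributes at least $\sigma_T^2/K$.

By~\eqref{eq:mgf}, each increment has fourth moment $O((\beta^2s_{T'}/k)^2)$, and these sum to $O(\sigma_T^4/k)$. The martingale central limit theorem now applies.
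\end{proof}

\section{Amplifying the bias}\label{sec:amplify}

It remains to prove Lemmas~\ref{lem:amplify} and~\ref{lem:final}. Both allow the algorithm to fail. For the analysis, we may therefore let an edge with an empty list delete an arbitrary colour at its new vertex, and continue.

\begin{lemma}[One edge]\label{lem:edge}
Let $V$ be a regular pool with profile $p$, and let $A$ be a set of colours with $y=p(A)>0$. Suppose that each palette in $V$ then loses at most $\Lambda^{-32}k$ colours. Join a vertex with palette $A$ to a uniform $v\in V$. The colour that it loses has a law within total variation distance $K\Lambda^{-32}(k/y)^2$ of the law $p(c)/y$ on $A$.
\end{lemma}

\begin{proof}
First use the original palettes. For $S\subseteq A$, put $X=|A_v\cap S|$ and $Y=|A_v\cap A|$. Let $Q=X/Y$, with $Q=0$ if $Y=0$. Since $QY=X$,
\[
 Q-\frac{p(S)}y=\frac{X-p(S)}y-Q\,\frac{Y-y}y .
\]
Now $\E X=p(S)$ and $\E Y=y$. Using the identity twice, followed by regularity, gives
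\[
 \Bigl|\E Q-\frac{p(S)}y\Bigr|
 =\frac1y\Bigl|\E\Bigl[\Bigl(Q-\frac{p(S)}y\Bigr)(Y-y)\Bigr]\Bigr|
 \le2\Lambda^{-32}(k/y)^2 .
\]
Also $\Prb(Y<y/2)\le4\Lambda^{-32}(k/y)^2$. When $Y\ge y/2$, the lost colours change the law by at most $2\Lambda^{-32}k/y$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:amplify}]
The degree bound follows from Chernoff's inequality, and we stop if it is ever violated. Every set $A$ of at least $m_0$ colours has $p(A)\ge k\Lambda^{-3}/K$, by nondegeneracy. Excluding earlier neighbours changes the law of the next neighbour by at most $k/|V|$. So by Lemma~\ref{lem:edge}, given the past, a new vertex with palette $A$ loses a colour whose law is within $\zeta=K\Lambda^{-26}$ of $p(c)/p(A)$.

For each new vertex $u$ and colour $c$, take an independent Poisson process of rate $p(c)$. At each step for $u$, advance its clock to the next point belonging to a colour of its current palette $A$, and \emph{propose} that colour. The proposal has law $p(c)/p(A)$. We can therefore couple the actual choice to it so that they differ with conditional probability at most $\zeta$. Except with probability $e^{-\sqrt k}$, every new vertex has at most $2\zeta k$ disagreements.

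Let $B_u(t)$ be the set of colours with no point in $[0,t]$, and let $t_u$ be the final time on the clock of $u$. Every colour of $A_u\triangle B_u(t_u)$ was proposed or chosen at a disagreement, so this set has size at most $4\zeta k$. The sets $B_u(\theta)$ are independent, and each contains the colours independently with probabilities $\bar p(c)=e^{-\theta p(c)}$. We may thus assume that $|B_u(\theta)|=m_0\pm k^{0.6}$ for all $u$, and that~\eqref{eq:gram} applies to the vectors $\one_{B_u(\theta)}-\bar p$.

As $|A_u|=m_0$ and the sets $B_u(t)$ are nested, we have $|A_u\triangle B_u(\theta)|\le8\zeta k+k^{0.6}$. Hence
\[
 \frac1{|V'|}\sum_{u\in V'}\bigl(\omega\cdot(\one_{A_u}-\bar p)\bigr)^2\le K\zeta^2k^2\qquad\text{for all }\omega\in[-1,1]^k .
\]
This implies that $V'$ is regular. Taking $\omega$ to be the sign of $p'-\bar p$ gives the bound on $p'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:final}]
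Add $\lceil0.9k\rceil$ new vertices and join each to $\lfloor0.91k\rfloor$ random vertices of $V$, all of these neighbours being distinct. Then join one last vertex to all the new vertices. At a cost of $O(k^4/|V|)$ in probability, we may regard the palettes of the chosen neighbours as independent samples from $V$.

Let $C_-$ be the set of colours with $p(c)\le\Lambda^{-3}$, and $C_+$ the set with $p(c)\ge1/100$. Degeneracy gives $|C_-|\ge0.1k$, and $\sum_cp(c)=m_0$ gives $|C_+|\ge0.11k$.

Follow a new vertex, with current palette $A$. While $p(A)\ge k\Lambda^{-5/2}$, Lemma~\ref{lem:edge} shows that each step takes a colour of $C_-$ with probability $o(1)$. There are at most $0.9k$ other colours. So, except with probability $e^{-k/K}$, we have $p(A)<k\Lambda^{-5/2}$ after $\lceil0.905k\rceil$ steps.

At every later step, Cauchy--Schwarz shows that each $c\in C_+\cap A$ is taken with probability at least
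\[
 \E\frac{\one[c\in A_v]}{|A\cap A_v|}\ge\frac{p(c)^2}{p(A)}\ge\frac{\Lambda^{5/2}}{10^4k},
\]
where the fraction is zero if $c\notin A_v$. At least $k/250$ steps remain. By a union bound, with probability $1-o(1)$ every new vertex uses all the colours of $C_+$. The last vertex then has at least $0.9k$ edges and at most $0.89k$ usable colours, so the algorithm fails.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BMN} A. Bar-Noy, R. Motwani and J. Naor, The greedy algorithm is optimal for on-line edge coloring, \emph{Inform. Process. Lett.} 44 (1992), 251--253.
\bibitem{BSVW24} J. Blikstad, O. Svensson, R. Vintan and D. Wajc, Online edge coloring is (nearly) as easy as offline, \emph{Proc. STOC} (2024).
\bibitem{BSVW25} J. Blikstad, O. Svensson, R. Vintan and D. Wajc, Online edge coloring: sharp thresholds, arXiv:2507.21560.
\bibitem{DS} P. Diaconis and D. Stroock, Geometric bounds for eigenvalues of Markov chains, \emph{Ann. Appl. Probab.} 1 (1991), 36--61.
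\bibitem{DGS} A. Dudeja, R. Goswami and M. Saks, Randomized greedy online edge coloring succeeds for dense and randomly-ordered graphs, \emph{Proc. SODA} (2025); arXiv:2406.13000.
\bibitem{GM} M. Gromov and V. D. Milman, A topological application of the isoperimetric inequality, \emph{Amer. J. Math.} 105 (1983), 843--854.
\bibitem{HH} P. Hall and C. C. Heyde, \emph{Martingale Limit Theory and Its Application}, Academic Press, 1980.
\bibitem{Keevash} P. Keevash, The terminal leave in random greedy hypergraph matching, arXiv:2610.20414.
\bibitem{KS} H. Kesten and B. P. Stigum, Additional limit theorems for indecomposable multidimensional Galton--Watson processes, \emph{Ann. Math. Statist.} 37 (1966), 1463--1481.
\bibitem{KLSST} J. Kulkarni, Y. P. Liu, A. Sah, M. Sawhney and J. Tarnawski, Online edge coloring via tree recurrences and correlation decay, \emph{Proc. STOC} (2022); arXiv:2111.00721.
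\bibitem{McDiarmid} C. McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics}, Cambridge University Press, 1989, 148--188.
\bibitem{Sinclair} A. Sinclair, Improved bounds for mixing rates of Markov chains and multicommodity flow, \emph{Combin. Probab. Comput.} 1 (1992), 351--370.
\end{thebibliography}

\end{document}
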